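\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\nh}{\nabla_{\mathbb{H}}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable surfaces and perimeter minimizers in $\hh^1$]{The Bernstein problem for stable Sobolev surfaces and for perimeter minimizers in the sub-Finsler Heisenberg group}
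\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Heisenberg group $\hh^1$ with a sub-Finsler structure of class $C^2_+$, vertical planes are the only complete, oriented, connected and stable surfaces that are locally intrinsic graphs of $W^{1,3}$ functions. The exponent $3$ is optimal. We also classify all global perimeter minimizers, with no regularity assumption. Apart from vertical half-spaces, they are bounded by entire locally Lipschitz $t$-graphs, parameterized by the convex non-affine solutions of a planar eikonal equation. In particular, every area-minimizing $\hh$-regular boundary is a vertical plane.
\end{abstract}

\maketitle

\section{Introduction}

The Bernstein problem in the Heisenberg group $\hh^1$ asks which complete surfaces are stable, or minimizing, for the sub-Riemannian area. Barone Adesi, Serra Cassano and Vittone \cite{BSV} showed that stable entire intrinsic graphs of class $C^2$ are vertical planes. Complete stable $C^2$ surfaces were treated in \cite{DGNP,HRR}, $C^1$ surfaces without singular points by Galli and Ritor\'e \cite{GaR}, and Lipschitz intrinsic graphs by Nicolussi Golo and Serra Cassano \cite{NS}. Giovannardi and Ritor\'e \cite[Theorem~6.3]{GR} obtained the same rigidity for complete stable $(X,Y)$-Lipschitz surfaces and every sub-Finsler structure of class $C^2_+$.

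Two results go below the Lipschitz class, both for entire intrinsic graphs in the sub-Riemannian case. Nicolussi Golo, Serra Cassano and Vedovato \cite{NSV} treat stable graphs of functions $u\in W^{1,p}_{loc}$ with $p>4$ and $\exp(\kappa|u_t|)\in L^1_{loc}$ for some $\kappa>0$, and ask whether these hypotheses are needed. There are stable counterexamples for $p<3$, see \cite{NS}. Young \cite{Yo} treats area-minimizing graphs that are assumed to be ruled. The case of area-minimizing graphs which are only $\hh$-regular, that is, of class $C^1$ in the intrinsic sense, is stated as an open problem in \cite{NS,Yo}; see also \cite{NSV,GV}. Many non-planar minimizers with singular points have been constructed \cite{CHY,MSV,Ri,NR,GPR}.

This paper has two main results. The first is Theorem~\ref{thm:stable}: \emph{a complete, oriented, connected and stable $W^{1,3}$ surface is a vertical plane}. It contains the theorems of \cite{GR} and \cite{NSV}, and it fails for every smaller exponent.

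The second is Theorem~\ref{thm:class}, which lists all the sets that minimize the perimeter in $\hh^1$. In the sub-Riemannian case, \emph{the nontrivial minimizers are the vertical half-spaces and the two sides of the graphs $t=g_\phi(x,y)+c$, where $\phi$ ranges over the convex non-affine solutions of}
\begin{equation}\tag{*}\label{eq:eik}
|\nabla\phi|=1\quad\text{a.e. in }\rr^2 .
\end{equation}
The function $g_\phi$ is locally Lipschitz, and its graph is made of horizontal half-lines that project to the gradient lines of $\phi$. For the sub-Finsler perimeter of a convex body $K$, the unit circle implicit in \eqref{eq:eik} is replaced by a rotated copy of $\ptl K$. We deduce in Theorem~\ref{thm:bernstein} that \emph{an area-minimizing $\hh$-regular boundary is a vertical plane}, which settles the open problem mentioned above. The analogous statement in $\hh^n$, $n\ge2$, has recently been disproved by Giovannardi and Verzellesi \cite{GV}. Our classification is global, and we make no claim on the regularity of sets that minimize only in a bounded domain.

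In Section~\ref{sec:first} we prove that area-stationary $W^{1,3}$ graphs are foliated by horizontal segments. The proofs in \cite{NS,GR,NSV} begin by constructing a regular flow of characteristic curves, and this is where exponential integrability is used in \cite{NSV}. We instead apply the commutator lemma of DiPerna and Lions \cite{DL} to obtain a linear equation for a measure on the space of horizontal lines. In Section~\ref{sec:stable} we conclude with the second variation argument of \cite{BSV,NS,GR}.

Sections~\ref{sec:calib}--\ref{sec:class} deal with minimizers and do not depend on the two previous ones. In Section~\ref{sec:calib} we show that every minimizer has a calibration independent of $t$. The reason is that a vertical translation by $a$, cut off at scale $R$ by a contact flow, costs at most $Ca^2/R$ in perimeter. Comparison with cut-off translations is an idea of Savin and Valdinoci \cite{SV}. Contact variations were studied, among others, by Nicolussi Golo \cite{Go}, who showed that stability under them does not give rigidity by itself. Here they are combined with the classical duality between minimizers and calibrations \cite{Fe,An}.

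An invariant calibration is the rotated gradient of a Lipschitz function $\phi$ on the plane. In Section~\ref{sec:rays} we study the segments along which $\phi$ has maximal slope, with tools that come from Monge's transport problem \cite{EG,CFM,Kl}. The classification is completed in Section~\ref{sec:class}.

\section{Preliminaries}

\subsection{The Heisenberg group}
We use the conventions of \cite{GR}. Points of $\hh^1=\rr^2\times\rr$ are written $p=(z,t)$ with $z=(x,y)$, and $\pi(p)=z$. The product is
\[
(x,y,t)*(x',y',t')=(x+x',y+y',t+t'+x'y-xy').
\]
The fields $X=\ptl_x+y\ptl_t$, $Y=\ptl_y-x\ptl_t$, $T=\ptl_t$ are left-invariant, $[X,Y]=-2T$, and $X,Y$ span the kernel of $\omega=dt-y\,dx+x\,dy$. We identify the horizontal vector $aX+bY$ with $(a,b)\in\rr^2$ and put $J(a,b)=(-b,a)$. Thus
\[
\nh f=(Xf,Yf)=\nabla_zf-f_t\,Jz .
\]
The horizontal line through $p$ with direction $e\in\sph^1$ is $r\mapsto p*(re,0)$. The dilations are $\delta_r(z,t)=(rz,r^2t)$, and $E_a=E+(0,a)$ denotes a vertical translate of a set $E$. Integrals are taken with respect to Lebesgue measure unless another measure is indicated. Functions of $z$ are also regarded as functions on $\hh^1$.

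On $\hh^1$ we mollify by $f_\eps(p)=\int\vartheta(p')f((\delta_\eps p')*p)\,dp'$, where $\vartheta\in C_0^\infty$ is a probability density. This operation commutes with $X$ and $Y$. On functions of $z$ it is an ordinary planar mollification.

\subsection{Sub-Finsler norms}
Throughout the paper $K\subset\rr^2$ is a convex body with $0\in\intt(K)$ and of class $C^2_+$, that is, $\ptl K$ is a $C^2$ curve of positive curvature. We set
\[
\norm{v}_*=\max_{v'\in K}\escpr{v,v'},\qquad \ell(v)=\norm{Jv}_* .
\]
Both functions are positive and $C^2$ away from the origin, and $\ell-c|\cdot|$ is convex for small $c>0$. Hence, for some $c>0$ and all unit vectors $e\ne e'$,
\begin{equation}\label{eq:convex}
\ell(e)+\ell(e')-\ell(e+e')\ge c\,|e-e'|^2,\qquad
\escpr{\nabla\ell(e'),e}<\ell(e)=\escpr{\nabla\ell(e),e}.
\end{equation}
The map $J\nabla\ell$ is a bijection from $\sph^1$ onto $\ptl K$, and
\begin{equation}\label{eq:busemann}
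\lim_{r\to+\infty}\big(\ell(re+v)-r\ell(e)\big)=\escpr{\nabla\ell(e),v}.
\end{equation}

\subsection{Sub-Finsler perimeter}
The $K$-perimeter $|\ptl E|_K(\Om)$ of a measurable set $E$ in an open set $\Om$ is the supremum of $\int_E\divv U$ over horizontal fields $U\in C_0^1(\Om)$ with values in $K$. For the unit disk it is the sub-Riemannian perimeter $|\ptl E|$. If this is locally finite, there is an outer horizontal unit normal $\nu$ such that, with $Z=-J\nu$,
\begin{equation}\label{eq:gauss}
\int_E\nh\zeta=\int\zeta\,\nu\,d|\ptl E|\quad(\zeta\in C_0^\infty),\qquad
|\ptl E|_K=\norm{\nu}_*|\ptl E|=\ell(Z)|\ptl E|,
\end{equation}
see \cite{FSS,PR}. Applying \eqref{eq:gauss} to $X\zeta$ and $Y\zeta$ gives
\begin{equation}\label{eq:divZ}
\int Z(\zeta)\,d|\ptl E|=\int_E(YX-XY)\zeta=2\int_ET\zeta .
\end{equation}
If $E=\{t>g(z)\}$ with $g$ locally Lipschitz, the image of $\nu|\ptl E|$ under $\pi$ is $(\nabla g+Jz)\,dz$.

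A set $E$ of locally finite perimeter is a \emph{minimizer} if $|\ptl E|_K(\Om)\le|\ptl E'|_K(\Om)$ whenever $\Om$ is bounded and open and $E\triangle E'\Subset\Om$. It is \emph{nontrivial} if neither $E$ nor its complement is null.

We call $p$ a \emph{flat point} of $E$ with normal $\nu\in\sph^1$ if $\delta_{1/r}(p^{-1}*E)\to\{\escpr{z,\nu}<0\}$ in $L^1_{loc}$ as $r\to0$. By the blow-up theorem of Franchi, Serapioni and Serra Cassano \cite[Theorem~4.1]{FSS}, $|\ptl E|$-almost every $p$ is flat with normal $\nu(p)$.

We also recall from \cite{FSS} that a nontrivial set with constant normal is a vertical half-space. Indeed, let $\nu=Y$ and $f=(\chi_E)_\eps$. Then $Xf=0$, $X(Yf)=-2Tf$ and $X(Tf)=0$. So the nonpositive function $Yf$ is affine along the integral lines of $X$, which forces $Tf=0$. Hence $\chi_E$ is a monotone function of $y$.

\subsection{Surfaces in $\hh^1$}\label{sc:surfaces}
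The \emph{intrinsic graph} of a continuous function $u$ on an open set $D\subset\rr^2$ is
\[
\Gr(u)=\{(x,u(x,t),t-xu(x,t)):(x,t)\in D\}.
\]
An open set $E$ has \emph{$\hh$-regular boundary} if near each boundary point $E=\{f<0\}$, with $f$ and $\nh f$ continuous and $\nh f\neq0$. Such an $f$ is Pansu differentiable \cite{FSS}, so all points of $\ptl E$ are flat. The two sides of an entire intrinsic graph have $\hh$-regular boundary when $u$ and the distribution $u_x+(u^2)_t$ are continuous \cite{ASV,BS}.

\begin{definition}
A set $S\subset\hh^1$ is a \emph{$W^{1,p}$ surface} if near each of its points it coincides, after a rotation about the $t$-axis, with the intrinsic graph of a continuous $W^{1,p}_{loc}$ function. It is \emph{complete} if every Lipschitz curve $[0,1)\to S$ has its limit in $S$.
\end{definition}

For $p=\infty$ these are the $(X,Y)$-Lipschitz surfaces \cite[Theorem~2.3]{GR}. Closed surfaces, and surfaces complete for the induced Riemannian distance, are complete in our sense.

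For $u\in C^0\cap W^{1,2}_{loc}(D)$ we write
\[
\nabla^u=\ptl_x+2u\,\ptl_t,\qquad w=\nabla^uu,\qquad k=2u_t .
\]
The sub-Finsler area of $\Gr(u)$ is $\int_DF(w)$, where $F(w)=\norm{\pm(w,-1)}_*$ and the sign depends on the orientation. In rotated coordinates $K$ is rotated too. In all cases $F\in C^2$, $F''>0$, and $F',F''$ are bounded. Replacing $u$ by $u+sv$ changes $w$ into $w+s(\nabla^uv+kv)+s^2(v^2)_t$. So the first two derivatives of the area at $s=0$ are the integrals in the next definition.

\begin{definition}\label{def:stable}
An oriented $W^{1,p}$ surface, $p\ge2$, is \emph{stable} if on every open piece which is, after a rotation, the graph of some $u\in C^0\cap W^{1,2}_{loc}(D)$, and for all $v\in C_0^\infty(D)$,
\begin{gather}
\int_DF'(w)(\nabla^uv+kv)=0,\label{eq:first}\\
\int_D\Big(F''(w)(\nabla^uv+kv)^2+2F'(w)(v^2)_t\Big)\ge0.\label{eq:second}
\end{gather}
\end{definition}

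These variations are induced by cut-offs of the horizontal fields $v(x,t+xy)Y$. Hence, by \cite[Theorem~5.2]{GR}, the stable surfaces of \cite{GR} are stable in this sense.

For $\theta\in L^\infty_{loc}(D)$, let $\nabla^u\theta$ be the distribution $\theta_x+(2u\theta)_t-k\theta$. The commutator lemma \cite[Lemma~II.1]{DL} states that, for $u\in W^{1,2}_{loc}$ and standard planar mollifiers $\rho_\eps$,
\begin{equation}\label{eq:DL}
\nabla^u(\theta*\rho_\eps)-(\nabla^u\theta)*\rho_\eps\to0\quad\text{in }L^2_{loc}(D).
\end{equation}

\section{The first variation for $W^{1,3}$ graphs}\label{sec:first}

Let $\mathcal P$ be the space of real polynomials of degree at most $2$. We say that $P\in\mathcal P$ is \emph{characteristic} on an interval $I$ if $(x,P(x))\in D$ and $P'(x)=2u(x,P(x))$ for all $x\in I$. These arcs of parabola correspond exactly to the horizontal segments contained in $\Gr(u)$. Put $O_P=\{x:(x,P(x))\in D\}$. The exponent $3$ enters through the following elementary fact:
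\begin{equation}\label{eq:three}
\text{if $j\in\mathcal P\setminus\{0\}$ and $j(x_0)=0$, then $|j'|^3/j^2$ is integrable on neither side of $x_0$.}
\end{equation}

\begin{proposition}\label{prop:ruled}
Let $u\in W^{1,3}_{loc}(D)$ be continuous and satisfy \eqref{eq:first}.
\begin{enumerate}
\item Through each $(x_0,t_0)\in D$ passes exactly one $P\in\mathcal P$ which is characteristic near $x_0$. It depends continuously on the point, and it is characteristic on the whole component of $O_P$ containing $x_0$.
\item There are open intervals $I\ni x_0$ and $\Lambda$, and a bi-Lipschitz curve $\tau\in\Lambda\mapsto P_\tau\in\mathcal P$, such that the $P_\tau$ are characteristic on $I$ and their graphs foliate a neighborhood of $(x_0,t_0)$. For a.e.\ $\tau$, the polynomial $j(\cdot,\tau)=\ptl_\tau P_\tau$ is positive on $I$.
\end{enumerate}
\end{proposition}

\begin{proof}
By exhaustion we may assume that $D$ and $u$ are bounded and $u\in W^{1,3}(D)$. We choose Borel representatives of $w$ and $k$, with $k$ equal to twice the classical derivative $u_t$ wherever this exists.

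\emph{Step 1. An equation in the space of parabolas.}
Equation \eqref{eq:first} says that $\nabla^u(F'(w))=0$. By \eqref{eq:DL}, the functions $M_\eps=F'(w)*\rho_\eps$ satisfy $\nabla^uM_\eps\to0$ in $L^2_{loc}$. Any $\beta(x,t,u,w)\in C_0^1(D\times\rr^2)$ can be written as $\tilde\beta(x,t,u,F'(w))$ with $\tilde\beta\in C^1_0$. The function $(\nabla^u+k)[\tilde\beta(x,t,u,M_\eps)]$ is a divergence, so its integral vanishes. Letting $\eps\to0$ we get
\begin{equation}\label{eq:kinetic}
\int_D(\beta_x+2u\beta_t+w\beta_u+k\beta)\,dx\,dt=0 .
\end{equation}
To $(x,t)\in D$ we associate the polynomial
\[
P^{x,t}(\xi)=t+2u(x,t)(\xi-x)+w(x,t)(\xi-x)^2 .
\]
Let $\mu$ be the image of Lebesgue measure under $(x,t)\mapsto(x,P^{x,t})$. The diffeomorphism $(x,P)\mapsto(x,P(x),P'(x)/2,P''/2)$ carries $\ptl_x$ to $\ptl_x+2u\ptl_t+w\ptl_u$. So \eqref{eq:kinetic} means that
\[
\ptl_x\mu=k\mu\quad\text{in }\{(x,P):x\in O_P\},
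\]
where $k$ stands for $k(x,P(x))$ and belongs to $L^3(\mu)$.

Disintegrate $\mu=\int\mu_P\,d\alpha(P)$, where $\alpha$ is the marginal of $\mu$ on $\mathcal P$. Since parabolas are null sets, $\alpha$ has no atoms. Testing with countably many functions of $x$, we find that $\mu_P'=k\mu_P$ in $O_P$ for $\alpha$-a.e.\ $P$. Hence, for $\alpha$-a.e.\ $P$, we have $\mu_P=\varrho\,dx$ with $\varrho$ locally absolutely continuous in $O_P$, and
\[
\varrho'=k\varrho,\qquad\int|k|^3\varrho\,dx<\infty .
\]
Moreover, for a.e.\ $x\in\{\varrho>0\}$ the derivative $u_t(x,P(x))$ exists and $P'(x)=2u(x,P(x))$, because both properties hold $\mu$-a.e. By continuity, $P$ is characteristic on each component of $\{\varrho>0\}$.

\emph{Step 2. The density does not vanish.}
For each compact interval $I$ with rational endpoints, the set of polynomials characteristic on $I$ has countably many isolated points. We discard them, as they form an $\alpha$-null set. Then, whenever $I\subset\{\varrho>0\}$, there are polynomials $P_n\to P$, $P_n\neq P$, characteristic on $I$. Along a subsequence, $(P_n-P)/\norm{P_n-P}$ converges to some $j\in\mathcal P\setminus\{0\}$. From $P_n'-P'=2u(x,P_n)-2u(x,P)$ we get $j'=kj$ a.e.\ on $I$, so $j/\varrho$ is a nonzero constant on $I$.

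Thus $\varrho$ agrees with an element of $\mathcal P$ on each component of $\{\varrho>0\}$. Since $|k|^3\varrho=|\varrho'|^3/\varrho^2$, property \eqref{eq:three} shows that no such component has an endpoint in $O_P$. Consequently, for a.e.\ $(x,t)\in D$, the polynomial $P=P^{x,t}$ is characteristic on the component of $O_P$ containing $x$.

\emph{Step 3. The foliation.}
At these points $w$ is locally bounded. Indeed, if $|w|$ is large, following $P^{x,t}$ over an interval of length $|w|^{-2/3}$ changes $t$ by $O(|w|^{-1/3})$ and changes the bounded function $u$ by $|w|^{1/3}$. Taking limits, we obtain through every point a polynomial that is characteristic on the corresponding component, with locally bounded coefficients.

Two characteristic polynomials through $(x_0,t_0)$ differ by $c(x-x_0)^2$ for some $c$. On the vertical segment between their graphs at abscissa $x$, the function $u$ varies by $|c||x-x_0|$. H\"older's inequality gives $\int|u_t|^3dt\ge|c|/|x-x_0|$ on almost every such segment, so $c=0$. Uniqueness and compactness give continuity, and (1) follows.

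For a small interval $I\ni x_0$ and $t$ near $t_0$, the polynomials through $(x_0,t)$ are characteristic on $I$, and by uniqueness they increase strictly with $t$ on $I$. Parameterized by $\tau=\int_IP$, they form a curve which is isometric for the norm of $L^1(I)$. So, for a.e.\ $\tau$, the polynomial $j=\ptl_\tau P_\tau$ is nonzero, and it is nonnegative on $I$. The injective Lipschitz map $(x,\tau)\mapsto(x,P_\tau(x))$ has Jacobian $j>0$ a.e., so preimages of null sets are null. As in Step~2, $j_x=kj$ a.e. Therefore
\[
\int_\Lambda\int_I\frac{|j_x|^3}{j^2}\,dx\,d\tau\le\int_D|k|^3<\infty,
\]
and (2) follows from \eqref{eq:three}.
\end{proof}

\section{The Bernstein problem for stable $W^{1,3}$ surfaces}\label{sec:stable}

\begin{theorem}\label{thm:stable}
Let $K\in C^2_+$ with $0\in\intt(K)$. Every complete, oriented, connected and stable $W^{1,3}$ surface $S\subset\hh^1$ is a vertical plane.
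\end{theorem}

\begin{proof}
By Proposition~\ref{prop:ruled}(1), each point of $S$ lies on a unique horizontal line that is contained in $S$ near that point, and every closed horizontal segment in $S$ extends inside $S$ beyond its endpoints. By completeness, $S$ is a disjoint union of entire horizontal lines.

Fix a point of $S$ and take the family $P_\tau$, $\tau\in\Lambda$, of Proposition~\ref{prop:ruled}(2). The corresponding lines are parameterized by
\[
\Gamma(x,\tau)=\big(x,\tfrac12P_\tau'(x),P_\tau(x)-\tfrac12xP_\tau'(x)\big),\qquad(x,\tau)\in\rr\times\Lambda .
\]
This map is continuous and injective. By invariance of domain its image is open in $S$. Observe that $j=\ptl_\tau P_\tau=\omega(\ptl_\tau\Gamma)$.

We claim that $j(\cdot,\tau)>0$ on all of $\rr$ for a.e.\ $\tau$. Given $(x_1,\tau_1)$, apply Proposition~\ref{prop:ruled}(2) at $\Gamma(x_1,\tau_1)$, in possibly rotated coordinates, to get $\tilde P_{\tilde\tau}$, $\tilde\Gamma$ and $\tilde j$. Near $(x_1,\tau_1)$ we have $\Gamma(x,\tau)=\tilde\Gamma(\tilde x,\tilde\tau(\tau))$, where $\tilde x$ is a smooth function of $(x,P_\tau)$. The polynomials that describe a given line in the two coordinate systems correspond under a local diffeomorphism of $\mathcal P$, so $\tau\mapsto\tilde\tau$ is bi-Lipschitz near $\tau_1$. The form $\omega$ is invariant under rotations and vanishes along the lines. Hence $j(x,\tau)=\tilde j(\tilde x,\tilde\tau)\,\tilde\tau'(\tau)\ne0$ for a.e.\ $\tau$ near $\tau_1$ and all $x$ in a fixed neighborhood of $x_1$. A countable covering proves the claim.

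It follows that $P_\tau(x)$ is strictly increasing in $\tau$ for every $x$. So the image of $\Gamma$ is the graph of the continuous function $u$ defined by $u(x,P_\tau(x))=P_\tau'(x)/2$ on the open set $D=\{(x,P_\tau(x)):x\in\rr,\tau\in\Lambda\}$. We have $dx\,dt=j\,dx\,d\tau$. If $\theta$ is locally Lipschitz in the variables $(x,\tau)$, integration by parts in these variables shows that $\theta\in W^{1,1}_{loc}(D)$, that $\theta_t=\theta_\tau/j$, and that $\nabla^u\theta$ is the $x$-derivative at fixed $\tau$. In particular
\[
k=\frac{j_x}{j},\qquad w=\frac{P_\tau''}{2},\qquad w_t=\frac{j_{xx}}{2j}.
\]
The quantity $\Delta=2jj_{xx}-j_x^2$ does not depend on $x$, and $\Delta\ge0$ because $j>0$. Thus $k^2j\le2j_{xx}$ is bounded, and $u\in W^{1,2}_{loc}(D)$. Integrating by parts in \eqref{eq:second} we obtain
\begin{equation}\label{eq:Q}
\int_DF''(w)\big((\nabla^uv+kv)^2-2w_tv^2\big)\ge0 .
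\end{equation}

Let $v=\psi(x)\eta(\tau)$ with $\psi\in C_0^1(\rr)$ and $\eta\in C_0^1(\Lambda)$. Then $v*\rho_\eps\to v$ uniformly, and $\nabla^u(v*\rho_\eps)\to\nabla^uv$ in $L^2$ by \eqref{eq:DL}. So \eqref{eq:Q} holds for $v$, and after an integration by parts in $x$ it reads
\[
\int_\Lambda F''(w)\,\eta^2\int_\rr\Big(j\,(\psi')^2-\frac{\Delta}{j}\,\psi^2\Big)dx\,d\tau\ge0 .
\]
Using a countable dense family of functions $\psi$, we see that for a.e.\ $\tau$ the inner integral is nonnegative for every $\psi$.

As in \cite{BSV}, this forces $j$ to be constant in $x$. Otherwise an affine change of variable and a multiplication by a constant reduce $j$ to $1+x^2$, so that $\Delta=4$. For $\psi=j^{-1/2}\psi_0(x/R)$, where $\psi_0$ is a cut-off function equal to $1$ near $0$, the inner integral tends to $\pi/2-2\pi<0$ as $R\to\infty$.

Therefore $P_\tau'$ does not depend on $\tau$, and $u$ is an affine function of $x$. So $S$ is locally a vertical plane. By connectedness it is an open subset of one plane, and by completeness it is the whole plane.
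\end{proof}

\begin{remark}
When $S$ is an entire intrinsic graph no rotated coordinates are needed in the proof. Hence a function $u\in W^{1,3}_{loc}(\rr^2)$ satisfying \eqref{eq:first} and \eqref{eq:second} is affine in $x$ and independent of $t$. This is the setting of \cite{NS,NSV}.
\end{remark}

\begin{remark}
The exponent $3$ is optimal. For the disk this follows from \cite[Theorem~7.1]{NS}. For any $K$, consider the classical foliation of the plane by the osculating parabolas $P_\tau(x)=x^3-(x-\tau)^3$ of the cubic $t=x^3$. They are characteristic for
\[
u(x,t)=\tfrac32\big(x^2-|t-x^3|^{2/3}\big),
\]
which belongs to $W^{1,p}_{loc}(\rr^2)$ for all $p<3$. Here $w=3\tau$, $j=3(x-\tau)^2$ and $\Delta=0$. In the variables $(x,\tau)$ the integrals in \eqref{eq:first} and \eqref{eq:second} become $\iint F'(w)(jv)_x=0$ and $\iint F''(w)jv_x^2\ge0$. The same computation applies in rotated coordinates, where $j$ still has a double zero. So $\Gr(u)$ is stable. Since $w$ is continuous, it is also $\hh$-regular. Thus minimality cannot be replaced by stability in Theorem~\ref{thm:bernstein}.
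\end{remark}

\section{Vertically invariant calibrations}\label{sec:calib}

From now on $c$ and $C$ in estimates denote positive constants depending only on $K$. A measurable horizontal field $V$ on $\hh^1$ is \emph{admissible} if $V\in K$ a.e.\ and $\divv V=0$ in the sense of distributions. For a set $E$ of locally finite perimeter we define the distribution
\[
\mu_{V,E}(\zeta)=\int\zeta\,d|\ptl E|_K-\int_E\escpr{V,\nh\zeta}.
\]
We say that $V$ \emph{calibrates} $E$ if $V$ is admissible and $\mu_{V,E}=0$. This relation is preserved by left translations and dilations.

\begin{lemma}\label{lem:mu}
Let $V$ be admissible.
\begin{enumerate}
\item $\mu_{V,E}$ is a nonnegative measure.
\item If $\Om$ is bounded and open and $E\triangle E'\Subset\Om$, then
\[
\mu_{V,E'}(\Om)-\mu_{V,E}(\Om)=|\ptl E'|_K(\Om)-|\ptl E|_K(\Om).
\]
\item If $V$ calibrates $E$ and $\Om$ is bounded, then $|\ptl E|(\Om)$ is bounded in terms of $\Om$ and $K$ only.
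\item If $V^n$ calibrates $E^n$, $V^n\to V$ weakly$^*$ and $E^n\to E$ in $L^1_{loc}$, then $V$ calibrates $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mollifications $V_\eps$ are smooth and admissible, so \eqref{eq:gauss} gives
\begin{equation}\label{eq:mulimit}
\mu_{V,E}(\zeta)=\lim_{\eps\to0}\int\zeta\,\big(\norm{\nu}_*-\escpr{V_\eps,\nu}\big)\,d|\ptl E| .
\end{equation}
This proves (1). The measures $\mu_{V,E'}-\mu_{V,E}$ and $|\ptl E'|_K-|\ptl E|_K$ are supported in the closure of $E\triangle E'$, and they agree on any $\zeta$ equal to $1$ near this compact set. This proves (2). For (3), test with a fixed $\zeta\ge\chi_\Om$. In (4), lower semicontinuity of the perimeter shows that $E$ has locally finite perimeter and that $\mu_{V,E}\le0$.
\end{proof}

\begin{proposition}\label{prop:dual}
A set of locally finite perimeter is a minimizer if and only if some field calibrates it.
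\end{proposition}

\begin{proof}
Calibrated sets are minimizers by Lemma~\ref{lem:mu}(1),(2). Conversely, let $E$ be a minimizer, $\Om$ a bounded open set and $\zeta_1,\zeta_2\in C_0^\infty(\Om)$. For small $s>0$ the function $f=\chi_E-s(\zeta_1+\zeta_2\chi_E)$ satisfies
\[
-\nh f=(1-s\zeta_2)\,\nu|\ptl E|+s\,(\nh\zeta_1+\chi_E\nh\zeta_2).
\]
We have $\nh f=\int\nh\chi_{\{f>r\}}\,dr$, and the coarea formula \cite{GN} gives the same identity for the total variation measures. So the polar vector of $\nh\chi_{\{f>r\}}$ agrees with that of $\nh f$ for a.e.\ $r$, and the coarea formula also holds for $\norm{\cdot}_*$. The sets $\{f>r\}$, $0<r<1$, are competitors for $E$ in $\Om$. Therefore $\int_\Om\norm{-\nh f}_*\ge|\ptl E|_K(\Om)$, which yields
\[
\int\zeta_2\,d|\ptl E|_K\le\int\norm{\nh\zeta_1+\chi_E\nh\zeta_2}_* .
\]
Hence $\nh\zeta_1+\chi_E\nh\zeta_2\mapsto\int\zeta_2\,d|\ptl E|_K$, for $\zeta_i\in C_0^\infty(\hh^1)$, is a well-defined linear functional on a subspace of $L^1(\hh^1;\rr^2)$. It is dominated by the sublinear functional $\int\norm{\cdot}_*$. A Hahn--Banach extension is represented by a field $V$ with values in $K$. Taking $\zeta_2=0$ gives $\divv V=0$, and taking $\zeta_1=0$ gives $\mu_{V,E}=0$.
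\end{proof}

A \emph{potential} is a function $\phi:\rr^2\to\rr$ such that $\phi(z')-\phi(z)\le\ell(z'-z)$ for all $z,z'$. Equivalently, $\phi$ is Lipschitz and $J\nabla\phi\in K$ a.e. The admissible fields independent of $t$ are exactly the fields $J\nabla\phi$ with $\phi$ a potential. We say that $\phi$ calibrates $E$ when $J\nabla\phi$ does. By \eqref{eq:mulimit}, and since $Z(\phi_\eps)\le\ell(Z)$, this is equivalent to
\begin{equation}\label{eq:potcal}
Z(\phi_\eps)\to\ell(Z)\quad\text{in }L^1_{loc}(|\ptl E|).
\end{equation}

\begin{theorem}\label{thm:potential}
A field that calibrates $E$ also calibrates every vertical translate of $E$. Every minimizer is calibrated by a potential.
\end{theorem}

\begin{proof}
Fix a bounded open neighborhood $\Om$ of $0$ and a function $\psi\in C_0^\infty(\Om)$ equal to $1$ near $0$. Let
\[
U=\psi T-\tfrac12(Y\psi)X+\tfrac12(X\psi)Y .
\]
The brackets $[U,X]$ and $[U,Y]$ are horizontal, so the flow $\varphi_s$ of $U$ preserves the horizontal distribution. Let $A_s(p)$ be the matrix of the restriction of $(d\varphi_s)_p$ to the horizontal plane. For a compactly supported horizontal field $W$,
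\[
\int_{\varphi_s(E)}\divv W=\int_E\divv\big(\Jac(\varphi_s)A_s^{-1}(W\circ\varphi_s)\big)=\int\escpr{W\circ\varphi_s,M_s\nu}\,d|\ptl E|,
\]
where $M_s=\Jac(\varphi_s)(A_s^{-1})^{\top}$ is smooth in $(s,p)$ and $M_0$ is the identity. It follows that $|\ptl\varphi_s(E)|_K(\Om)=\int_\Om\norm{M_s\nu}_*\,d|\ptl E|$.

Suppose that $V$ calibrates $E$. Since $\norm{\cdot}_*$ is $C^2$ away from $0$, Lemma~\ref{lem:mu}(2),(3) give, for $|s|\le1$,
\[
\mu_{V,\varphi_s(E)}(\Om)+\mu_{V,\varphi_{-s}(E)}(\Om)=\int_\Om\big(\norm{M_s\nu}_*+\norm{M_{-s}\nu}_*-2\norm{\nu}_*\big)\,d|\ptl E|\le Cs^2 .
\]
Both terms on the left are nonnegative. As $U=T$ near $0$, there are $s_0>0$ and a Euclidean ball $\Om'$ centered at $0$, both independent of $E$, such that $\varphi_s(E)\cap\Om'=E_s\cap\Om'$ for $|s|\le s_0$. So every calibrated pair satisfies
\[
\mu_{V,E_s}(\Om')\le Cs^2\qquad(|s|\le s_0).
\]
Fix $a\in\rr$ and apply this to the pair $V\circ\delta_R$, $\delta_{1/R}E$, with $s=a/R^2$ and $R$ large. The measures $\mu$ scale like the perimeter, with exponent $3$. Hence
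\[
\mu_{V,E_a}(\delta_R\Om')\le CR^3(a/R^2)^2=Ca^2/R .
\]
Letting $R\to\infty$ we get $\mu_{V,E_a}=0$.

Equivalently, all the fields $V(z,t+a)$ calibrate $E$. So do the averages $\frac1{2n}\int_{-n}^nV(z,t+a)\,da$ and their weak$^*$ limit points, which do not depend on $t$. The second assertion now follows from Proposition~\ref{prop:dual}.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\phi$ calibrate $E$ and let $p$ be a flat point with normal $\nu=JZ$. Then $\phi$ is differentiable at $z_0=\pi(p)$, and $\nabla\phi(z_0)=\nabla\ell(Z)$.
\end{lemma}

\begin{proof}
The potential $(\phi(z_0+rz)-\phi(z_0))/r$ calibrates $\delta_{1/r}(p^{-1}*E)$. By Lemma~\ref{lem:mu}(4), any locally uniform limit $\bar\phi$ of these potentials as $r\to0$ calibrates $\{\escpr{z,\nu}<0\}$. Then \eqref{eq:potcal} gives $\bar\phi(sZ)=s\ell(Z)$ for all $s\in\rr$. Therefore
\[
s\ell(Z)-\ell(sZ-z)\le\bar\phi(z)\le\ell(sZ+z)-s\ell(Z).
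\]
By \eqref{eq:busemann}, $\bar\phi(z)=\escpr{\nabla\ell(Z),z}$. All limits are thus the same linear function.
\end{proof}

\section{The rays of a potential}\label{sec:rays}

Fix a potential $\phi$. We write $z\preceq z'$ if $\phi(z')-\phi(z)=\ell(z'-z)$, and $z\prec z'$ if moreover $z\ne z'$. This is a closed partial order. If $z\prec z'$, the segment $[z,z']$ is totally ordered. If $z\prec z'\prec z''$, the strict convexity of $\ell$ places $z'$ on $[z,z'']$.

Let $G$ be the set of points having both a strict predecessor and a strict successor, and $N$ the set of points having one but not the other. The points comparable with a given $z\in G$ form an ordered closed interval of a line, with increasing direction $e(z)\in\sph^1$. We call the relative interior of this interval the \emph{ray} of $z$. The rays partition $G$. For $a>0$ we define
\begin{align*}
G_a&=\{z: z-ae\preceq z\preceq z+ae\text{ for some }e\in\sph^1\},\\
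U^+&=\{z:\text{there is $e\in\sph^1$ with }z\preceq z+re\text{ for all }r>0\},\\
U^-&=\{z:\text{there is $e\in\sph^1$ with }z-re\preceq z\text{ for all }r>0\},\\
b(z)&=\sup\{|z-z'|:z'\preceq z\}\in[0,\infty].
\end{align*}
By compactness of $\sph^1$, the three sets are closed, $b$ is upper semicontinuous, and $U^-=\{b=\infty\}$. Also $G=\bigcup_aG_a$.

Replacing $(E,K,\phi)$ by $(\hh^1\setminus E,-K,-\phi)$ preserves calibration, reverses the order, and exchanges $U^+$ and $U^-$. We refer to this operation as \emph{the symmetry}. The first three items of the next lemma are standard in transport theory \cite{EG,CFM}.

\begin{lemma}\label{lem:rays}
\begin{enumerate}
\item If $z,z'\in G_a$, then $a|e(z)-e(z')|\le C|z-z'|$.
\item The set $N$ is null.
\item If $\phi$ is differentiable at a point $z$ of an ordered closed segment with increasing direction $e$, then $\nabla\phi(z)=\nabla\ell(e)$.
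\item If $U^+$ and $U^-$ are both nonempty, all the vectors $e$ occurring in their definitions coincide.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $e=e(z)$, $e'=e(z')$ and $v=(z-z')/a$. Add the upper bounds for $\phi(z+ae)-\phi(z'-ae')$ and $\phi(z'+ae')-\phi(z-ae)$. By \eqref{eq:convex},
\[
2c\,|e-e'|^2\le\ell(e+e'+v)+\ell(e+e'-v)-2\ell(e+e').
\]
We may assume that $|v|$ is small. The right side is at most $C|v|$, so $|e+e'|\ge1$. Then the right side is at most $C|v|^2$.

(2) The Borel sets $G_a\cap\{b=r\}$, $a<r<2a$, are disjoint, so one of them is null. Its image under the Lipschitz map $z\mapsto z-re(z)$ contains every point that has no strict predecessor and has a successor at distance $3a$. Now take $a=1/n$, and use the symmetry for the remaining points of $N$.

(3) The function $v\mapsto\ell(v)-\escpr{\nabla\phi(z),v}$ is nonnegative and vanishes at $e$.

(4) If $z\preceq z+re$ and $z'-re'\preceq z'$, then
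\[
r\ell(e)+r\ell(e')+\phi(z)-\phi(z')=\phi(z+re)-\phi(z'-re')\le r\ell(e+e')+\ell(z-z').
\]
Let $r\to\infty$ and use \eqref{eq:convex}.
\end{proof}

In the rest of the section $\phi$ calibrates a Borel set $E$. By Lemmas~\ref{lem:flat} and \ref{lem:rays}(3), outside a $|\ptl E|$-null set the vector $Z(p)$ is a Borel function of $\pi(p)$, and
\begin{equation}\label{eq:Zray}
Z(p)\text{ is the direction of every ordered segment containing }\pi(p).
\end{equation}
For $p=(z,t)$ with $z\in G$, put $\Psi_r(p)=p*(re(z),0)$. The \emph{lifted ray} of $p$ consists of the points $\Psi_r(p)$ that project to the ray of $z$.

\begin{lemma}\label{lem:invariance}
For a.e.\ $p\in\pi^{-1}(G)$, we have $\chi_E=\chi_E(p)$ almost everywhere on the lifted ray of $p$. Hence $E$ can be modified on a null set so that $\chi_E$ is Borel and constant on every lifted ray.
\end{lemma}

\begin{proof}
Fix $a>0$ and $r\in\rr$. Let $A$ be a compact set of points $p$ such that $\pi(p)$ and $\pi(\Psi_r(p))$ lie in $G_a$ and on the same ray. Let $A'\subset\pi^{-1}(G_a)$ be the compact union of the sets $\Psi_s(A)$, for $s$ between $0$ and $r$. By Lemma~\ref{lem:rays}(1), the inverse maps $\Psi_{-s}:\Psi_s(A)\to A$ are uniformly Lipschitz. Let $W$ be a continuous extension of $e|_{G_a}$ to $\rr^2$, viewed as a horizontal field, and let $f_\eps=(\chi_E)_\eps$. Then, for some $L$ independent of $\eps$,
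\[
\int_A|f_\eps\circ\Psi_r-f_\eps|\le L\int_{A'}|Wf_\eps| .
\]
Since $\nh f_\eps$ is the mollification of $-\nu|\ptl E|$, $W$ is continuous and $A'$ is compact,
\[
\limsup_{\eps\to0}\int_{A'}|Wf_\eps|\le\int_{A'}|\escpr{W,\nu}|\,d|\ptl E| ,
\]
and the last integral vanishes by \eqref{eq:Zray}. So $\chi_E\circ\Psi_r=\chi_E$ a.e.\ on $A$. Letting $a\to0$ and applying Fubini's theorem in $(p,r)$ proves the first assertion. For the second, declare $p\in\pi^{-1}(G)$ to be in $E$ exactly when almost all of its lifted ray is in $E$.
\end{proof}

We choose this representative. Given a probability density $\rho\in C_0^\infty(\rr)$, we set
\begin{equation}\label{eq:fmq}
f=\int\rho(a)\chi_{E_a}\,da,\qquad m=\int\rho(a)|\ptl E_a|\,da,\qquad q=2Tf=2\int\rho'(a)\chi_{E_a}\,da .
\end{equation}
The function $q$ is bounded. It is constant on lifted rays, because vertical translations permute them. The measures $m$ and $|\ptl E|$ have the same image under $\pi$. Since $Z$ depends only on $z$, formulas \eqref{eq:divZ} and \eqref{eq:potcal} give
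\begin{equation}\label{eq:balance}
\int Z(\zeta)\,dm=-\int q\,\zeta\quad(\zeta\in C_0^\infty),\qquad Z(\phi_\eps)\to\ell(Z)\ \text{ in }L^1_{loc}(m).
\end{equation}

For $p=(z,t)$ and $p'=(z',t')$, write $p\preceq p'$ if $z\preceq z'$ and $p'=p*(z'-z,0)$. For a compact set $A\subset\hh^1$, let $A^+$ be the set of points $p'$ such that $p\preceq p'$ for some $p\in A$. Define $A^-$ by reversing the order. The set $A^\pm$ is closed, and it is compact if $\pi(A)\cap U^\pm=\emptyset$. The next lemma is a form of the mass balance along transport rays, and the perturbation of $\phi$ in its proof follows \cite{EG,Kl}.

\begin{lemma}\label{lem:flux}
Let $A\subset\hh^1$ be compact and let $\theta\ge0$ be a smooth function on $\rr$. Then
\begin{align}
\int_{A^+}\theta'(\phi)\,\ell(Z)\,dm&\le-\int_{A^+}\theta(\phi)\,q&&\text{if }\pi(A)\cap U^+=\emptyset,\label{eq:flux+}\\
-\int_{A^-}\theta'(\phi)\,\ell(Z)\,dm&\le\int_{A^-}\theta(\phi)\,q&&\text{if }\pi(A)\cap U^-=\emptyset.\label{eq:flux-}
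\end{align}
\end{lemma}

\begin{proof}
By the symmetry it is enough to prove \eqref{eq:flux+}. Let $d(p',p)$ be the least value of $\int\ell(\dot\gamma)$ over horizontal curves $\gamma$ from $p'$ to $p$. Consider the continuous function
\[
\psi(p)=\min_{p'\in A}\big(\phi(p')+d(p',p)\big).
\]
We have $d(p',p)\ge\ell(\pi(p)-\pi(p'))$, with equality exactly when the two points are joined by a horizontal segment. Hence $\psi\ge\phi$ and $\{\psi=\phi\}=A^+$. Also $\psi(p*(v,0))-\psi(p)\le\ell(v)$ for all $p$ and $v$, so that $Z(\psi_\eps)\le\ell(Z)$.

Take a smooth nonincreasing function $\beta$ with $\beta=1$ on $(-\infty,0]$ and $\beta=0$ on $[1,\infty)$, and a cut-off function $\eta\ge0$ equal to $1$ near $A^+$. We insert
\[
\zeta=\eta\,\theta(\phi_\eps)\,\beta\big(n(\psi_\eps-\phi_\eps)\big)
\]
in \eqref{eq:balance}. The $Z$-derivative of the last factor is at least $-n\norm{\beta'}_\infty(\ell(Z)-Z(\phi_\eps))$, which tends to $0$ in $L^1_{loc}(m)$. Letting $\eps\to0$ and writing $\beta_n=\beta(n(\psi-\phi))$, we get
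\[
\int\beta_n\big(Z(\eta)\theta(\phi)+\eta\,\theta'(\phi)\ell(Z)\big)\,dm\le-\int\beta_n\,\eta\,\theta(\phi)\,q .
\]
Finally, $\beta_n\to\chi_{A^+}$ pointwise and boundedly as $n\to\infty$.
\end{proof}

\section{The Bernstein problem for perimeter minimizers}\label{sec:class}

Let $\mathcal C_K$ be the set of convex, non-affine functions $\phi:\rr^2\to\rr$ such that
\[
\phi(0)=0,\qquad J\nabla\phi\in\ptl K\quad\text{a.e.}
\]

\begin{proposition}\label{prop:structure}
Let a potential $\phi$ with $\phi(0)=0$ calibrate a nontrivial set $E$. Then $U^+\cup U^-\ne\emptyset$. If both sets are nonempty, $E$ is a vertical half-space. If $U^-=\emptyset$, then $U^+=\rr^2$, $\phi\in\mathcal C_K$, and $E=\{t>g(z)\}$ up to a null set, where $g$ is locally Lipschitz and
\begin{equation}\label{eq:gradient}
|\nabla g+Jz|\le C\,b(z)\quad\text{a.e.}
\end{equation}
In this case the graph of $g$ is a union of horizontal half-lines, and the part of it over any ray is a lifted ray.
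\end{proposition}

\begin{proof}
We use the notation \eqref{eq:fmq}.

\emph{Step 1. We have $q\le0$ a.e.\ outside $\pi^{-1}(U^+)$, and $q\ge0$ a.e.\ outside $\pi^{-1}(U^-)$.}
If the first assertion fails, there is a compact set $A\subset\{q>0\}$ of positive measure with $\pi(A)$ disjoint from $U^+\cup N$. A point of $A^+\setminus\pi^{-1}(N)$ lies in $A$ or on the lifted ray of a point of $A$. So $q>0$ a.e.\ on $A^+$, which contradicts \eqref{eq:flux+} with $\theta=\exp$. The second assertion follows by the symmetry.

\emph{Step 2. The measure $|\ptl E|$ is concentrated on $\pi^{-1}(U^+\cup U^-)$.}
Let $A$ be compact with $\pi(A)$ disjoint from $U^+\cup U^-$. Suppose that $z\in\pi(A)$ and $z\prec z'\in U^-$. Then $z'\notin G$, since otherwise $z$ would lie on the backward half-line of $z'$ and would belong to $U^-$. Thus $\pi(A^+)\cap U^-\subset N$, and Step~1 gives $q\ge0$ a.e.\ on $A^+$. Now \eqref{eq:flux+} with $\theta=\exp$ yields $m(A)=0$, as required.

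Since $E$ is nontrivial, $U^+\cup U^-\ne\emptyset$. If both sets are nonempty, Lemma~\ref{lem:rays}(4) and \eqref{eq:Zray} show that $\nu$ is constant, so $E$ is a vertical half-space.

Assume from now on that $U^-=\emptyset$. Then $b$ is finite and upper semicontinuous, hence locally bounded. By Step~1, $Tf\ge0$ for every $\rho$. So $E=\{t>g(z)\}$ up to a null set, for a measurable function $g:\rr^2\to[-\infty,\infty]$. As $0\le f\le1$, we also have $\int q(z,t)\,dt\le2$ for a.e.\ $z$.

\emph{Step 3. The image $\lambda$ of $|\ptl E|$ under $\pi$ satisfies $\lambda\le Cb\,dz$.}
Let $B$ be a closed disk of radius $r$ and put $B'=B\cap U^+$. By Step~2, $\lambda(B)=\lambda(B')$, and we may assume $B'\neq\emptyset$. Let $z_0$ maximize $b$ on $B'$, and let $B''$ be the compact set of all $z'$ such that $z'\preceq z$ for some $z\in B'$.

If $z'\prec z\in B'$ and $a=|z-z'|$, then $a\le b(z_0)$, and both $z$ and $z_0$ lie in $G_a$. By Lemma~\ref{lem:rays}(1), the point $z'=z-ae(z)$ is within distance $Cr$ of $z_0-ae(z_0)$. So $B''$ lies in the $Cr$-neighborhood of a segment of length $b(z_0)$, and $|B''|\le Cr(r+b(z_0))$.

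Choose a nonincreasing $\theta$ with $0\le\theta\le Cr$ and $\theta'=-1$ on $\phi(B)$. Applying \eqref{eq:flux-} to $A=B'\times[-n,n]$ and letting $n\to\infty$, we obtain
\[
\lambda(B)\le Cr\int_{B''\times\rr}q\le Cr\,|B''|\le Cr^2\big(r+\max_Bb\big).
\]
As $b$ is upper semicontinuous, the upper density of $\lambda$ is at most $Cb(z)$ at every $z$. This proves the claim.

\emph{Step 4. The function $g$ is locally Lipschitz.}
Take $\rho_n\in C_0^\infty(\rr)$ with $\chi_{[-n,n]}\le\rho_n\le1$, and put $g_n=\int_0^g\rho_n(s)\,ds$. Testing \eqref{eq:gauss} with functions $\xi(z)\rho_n(t)$ shows that the distribution $\nabla g_n+\rho_n(g)Jz$ is the image of $\rho_n(t)\nu|\ptl E|$ under $\pi$. By Step~3,
\[
|\nabla g_n+\rho_n(g)Jz|\le Cb .
\]
So the functions $g_n$ are locally equi-Lipschitz, and they converge to $g$ a.e. The cases $g\equiv\pm\infty$ are excluded because $E$ is nontrivial. Hence $g$ has a finite, locally Lipschitz representative, and \eqref{eq:gradient} holds.

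\emph{Step 5. Conclusion.}
The support of $|\ptl E|$ is the whole graph of $g$, so Step~2 shows that the closed set $U^+$ is $\rr^2$. If $z_0\preceq z_0+re$ for all $r>0$, then by \eqref{eq:busemann}
\[
\phi(z)\ge\lim_{r\to\infty}\big(\phi(z_0)+r\ell(e)-\ell(z_0+re-z)\big)=\phi(z_0)+\escpr{\nabla\ell(e),z-z_0}.
\]
Thus $\phi$ is convex and $J\nabla\phi\in\ptl K$ a.e. It is not affine, because $U^-=\emptyset$.

Since $\rr^2=G\cup N$, almost every point lies in $G$. Suppose that the graph over the ray of $z\in G$ is not a lifted ray. Then, for all $t$ in some interval, the lifted ray of $(z,t)$ meets both open sets $\{t>g\}$ and $\{t<g\}$. By Lemma~\ref{lem:invariance}, applied to $\{t>g\}$, this happens only for a null set of points $z$. Passing to the limit from the other points, we find from every $z\in\rr^2$ an ordered half-line $z+[0,\infty)e$ over which the graph is a horizontal half-line. If $z\in G$, then necessarily $e=e(z)$. This proves the last assertion.
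\end{proof}

\begin{theorem}[Classification of minimizers]\label{thm:class}
Let $K\in C^2_+$ with $0\in\intt(K)$.
\begin{enumerate}
\item For each $\phi\in\mathcal C_K$ there is exactly one locally Lipschitz function $g=g_\phi$ on $\rr^2$ such that $g(0)=0$ and
\begin{equation}\label{eq:gphi}
\escpr{J\nabla\phi,\nabla g+Jz}=\norm{\nabla g+Jz}_*\quad\text{a.e.}
\end{equation}
The map $\phi\mapsto g_\phi$ is injective, and the graph of $g_\phi$ is a union of horizontal half-lines.
\item Up to null sets, the nontrivial minimizers of the $K$-perimeter in $\hh^1$ are exactly the vertical half-spaces and the sets
\[
\{t>g_\phi(z)+a\},\quad\phi\in\mathcal C_K,\qquad\qquad\{t<g_\phi(z)+a\},\quad\phi\in\mathcal C_{-K},
\]
where $a\in\rr$ and, in the last family, $g_\phi$ is defined using the body $-K$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:potcal}, a potential $\phi$ calibrates the epigraph of a locally Lipschitz function $g$ if and only if \eqref{eq:gphi} holds. So (2) follows from (1), Propositions~\ref{prop:dual} and \ref{prop:structure}, Theorem~\ref{thm:potential}, and the symmetry.

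Let $\phi\in\mathcal C_K$. If $\nabla\phi(z)=\nabla\ell(e)$, convexity gives $\phi(z+re)\ge\phi(z)+r\ell(e)$, so $z\preceq z+re$ for all $r>0$. As $\phi$ is not affine, at least two directions $e$ occur. By Lemma~\ref{lem:rays}(4), $U^-=\emptyset$. Hence the last case of Proposition~\ref{prop:structure} applies to every solution of \eqref{eq:gphi}. In particular its graph is a union of horizontal half-lines.

\emph{Existence.}
Write $\phi=\sup_iL_i$ for a finite or countable family of tangent affine functions, with gradients $\nabla\ell(e_i)$ and distinct $e_i\in\sph^1$. For $n\ge2$ let $\phi^n=\max_{i\le n}L_i$. On the polygon $\{\phi^n=L_i\}$, $i\le n$, we define
\[
b_n=\min_{l\le n,\ l\ne i}\ \frac{L_i-L_l}{\escpr{\nabla(L_i-L_l),e_i}}\ge0,\qquad W_n=2b_ne_i .
\]
The denominators are positive by \eqref{eq:convex}. The function $b_n$ vanishes on the boundary of the polygon, and its derivative in the direction $e_i$ is $1$. So $W_n$ is Lipschitz on $\rr^2$ and $\divv W_n=2$. There is therefore a function $g_n$ with $g_n(0)=0$ and $J\nabla g_n=z-W_n$, that is, $\nabla g_n+Jz=JW_n$. The pair $\phi^n,g_n$ satisfies \eqref{eq:gphi}.

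On the same polygon, $\phi^n(z)-\phi^n(z-re_i)=r\ell(e_i)$ for $0\le r\le b_n(z)$. Since $\phi^n\to\phi$ locally uniformly and $U^-=\emptyset$, the functions $b_n$ are locally uniformly bounded. So a subsequence of $g_n$ converges locally uniformly to a locally Lipschitz function $g$. By Lemma~\ref{lem:mu}(4), $\phi$ calibrates $\{t>g\}$.

\emph{Uniqueness.}
Let $h$ be the difference of two solutions. By Proposition~\ref{prop:structure}, $h$ is constant on the closure of each ray, and $|\nabla h|\le Cb$ a.e. Fix $\eps>0$. Then $h$ is locally $C\eps$-Lipschitz on the open set $\{b<\eps\}$.

For $n\ge1$ let $B_n=\{n\eps\le b<(n+1)\eps\}$. Since $U^+=\rr^2$, we have $B_n\subset G_{n\eps}$. The map $R(z)=z-n\eps\,e(z)$ sends $B_n$ into $\{b<\eps\}$, and $h=h\circ R$ on $B_n$. By Lemma~\ref{lem:rays}(1), $R$ is Lipschitz with a constant independent of $n$ and $\eps$. Hence $|\nabla h|\le C\eps$ at every density point of $B_n$ where $h$ is differentiable. Thus $|\nabla h|\le C\eps$ a.e.\ in $\rr^2$ for every $\eps$, and $h=0$.

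\emph{Injectivity.}
Equation \eqref{eq:gphi} determines $\nabla\phi$ a.e.\ on $\{\nabla g+Jz\neq0\}$. This set has positive measure in every disk, because $Jz$ is not a gradient there. So two functions in $\mathcal C_K$ with the same $g$ have equal gradients on a dense set. The gradient of a convex function is continuous on the set where it exists, so the two functions coincide.
\end{proof}

\begin{remark}
Let $K$ be the unit disk. Then $\phi=|z|$ gives the plane $t=0$, and $\phi=|x|$ gives the paraboloid $t=xy$. By uniqueness and injectivity, the graph of $g_\phi$ is invariant under dilations exactly when $\phi$ is positively homogeneous. This means that $\phi(z)=\max_{e\in\Theta}\escpr{z,e}$ for a closed set $\Theta\subset\sph^1$ with at least two points; compare the cones in \cite{NR}.
\end{remark}

\begin{theorem}[Bernstein's theorem for $\hh$-regular boundaries]\label{thm:bernstein}
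Let $K\in C^2_+$ with $0\in\intt(K)$, and let $E$ be a nontrivial minimizer such that every point of $\ptl E$ is flat. Then $\ptl E$ is a vertical plane. This applies to every minimizer with $\hh$-regular boundary. In particular, if $u$ and $u_x+(u^2)_t$ are continuous on $\rr^2$ and $\Gr(u)$ bounds a minimizer, then $\Gr(u)$ is a vertical plane.
\end{theorem}

\begin{proof}
Suppose that $E$ is not equivalent to a vertical half-space. By Theorem~\ref{thm:class} and the symmetry, we may assume that $E$ is equivalent to an entire epigraph calibrated by some $\phi\in\mathcal C_K$. Then $\pi(\ptl E)=\rr^2$. By Lemma~\ref{lem:flat}, $\phi$ is differentiable and $J\nabla\phi\in\ptl K$ at every point.

Let $v$ be the midpoint of two distinct values of $\nabla\phi$. Then $Jv\in\intt(K)$, and $\phi(z)-\escpr{v,z}$ is bounded below by convexity. For $\eps>0$, the function $\phi(z)-\escpr{v,z}+\eps\sqrt{1+|z|^2}$ has a minimum point, at which $|\nabla\phi-v|\le\eps$. For small $\eps$ this contradicts $J\nabla\phi\in\ptl K$.

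So $E$ is equivalent to a vertical half-space. Its flat points are those of the bounding plane, and therefore $\ptl E$ is this plane. The remaining assertions follow from \S\ref{sc:surfaces}.
\end{proof}

\end{document}
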